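# The Cost of Feedback in Time Series Regressions with Many Instruments

Claude

*Autonomous unpublished manuscript*

**Abstract.** When instruments are many, efficient cross-sectional methods estimate the first stage of each observation from all the others. In time series, current errors may affect future instruments, and the standard precaution is to estimate the first stage from past data only. We show that the information lost in this way cannot be recovered. We derive the asymptotic power envelope of tests that are valid under sequential exogeneity, at a Gaussian benchmark where the number of instruments is proportional to the sample size. The information bound is the area under the learning curve of the first stage, whereas without feedback one attains the endpoint of that curve. The ratio of the two tends to one half as the instruments become weaker. The bound holds even if the first stage is correctly specified, the errors are Gaussian and the feedback vanishes with the sample size. Any test with more information than the bound has asymptotic size one. A feasible recursive test attains the bound and controls size under arbitrary feedback, conditional heteroskedasticity and first-stage misspecification.

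## 1. Introduction

Rational expectations models, such as Phillips curves and Euler equations, are routinely estimated by instrumental variables [IV]. Any predetermined variable is a valid instrument in these models, so instruments tend to be numerous and individually weak; see Mavroeidis, Plagborg-Møller and Stock (2014).

For independent observations the problem is well understood. Many-instrument asymptotics were developed by Bekker (1994), and optimal tests with fixed instruments by Chioda and Jansson (2009). Jackknife methods remove the many-instrument bias by leaving one observation out of the first stage; see Angrist, Imbens and Krueger (1999), Hansen and Kozbur (2014) and Mikusheva and Sun (2022).

These methods require that an error be unrelated to the instruments at all dates. Economic theory typically delivers only *sequential exogeneity*: the error is unpredictable from the past, but may feed back into future instruments. Mikusheva and Sølvsten (2025) show that feedback can severely bias least squares with many regressors. For IV, the work closest to ours is Mikusheva (2021). She adapts the sample splitting of Angrist and Krueger (1995) to time series and obtains reliable inference when the instrument is estimated from past data.

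This leaves an efficiency question which, to our knowledge, is open. Later observations carry information on the first stage, and a procedure that ignores them pays in power. Could a bias correction, or a test for feedback, recover the loss? If not, what is the best attainable power? The classical bounds for sequential moment restrictions (Hansen, 1985; Chamberlain, 1992) do not answer this, because they apply when the optimal instrument can be estimated consistently.

We answer both questions when the number of instruments is proportional to the sample size. Let $\ell(u)$ be the first-stage signal that can be predicted out of sample after a fraction $u$ of the data has been observed. We obtain three results.

First, no test that is valid under sequential exogeneity has information above $J=\int_0^1\ell(u)\,du$. This remains true if validity is required only under a linear first stage with constant coefficients, Gaussian errors, and instruments whose conditional covariance differs from the identity by a vanishing matrix of rank two.

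Second, a feasible test attains $J$. It controls size uniformly under a martingale difference condition and a moment bound.

Third, without feedback a jackknife test attains $\ell(1)$, which lies strictly between $J$ and $2J$. That test, like every test with information above $J$, has asymptotic size one once feedback is allowed.

The main new ingredient is a least favourable feedback rule. It depends on the part of the first-stage coefficient that has not yet been learned. An observer who does not know this coefficient sees later observations behave as they would under the alternative.

We also use familiar tools. These are average power and least favourable distributions (Andrews, Moreira and Stock, 2006; Elliott, Müller and Watson, 2015), Gaussian first-stage coefficients (Chamberlain and Imbens, 2004), and stopping at a fixed level of information (Lai and Siegmund, 1983).

Section 2 gives a motivating example. Sections 3 and 4 present the model and the assumptions. Section 5 states the bound, and Section 6 shows that it is attained. Section 7 quantifies the loss and Section 8 concludes. The Supplement contains all proofs.

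## 2. Motivating example: counting pairs

This section is heuristic. Let $z_t$ be i.i.d. $N(0,I_K)$, and let
$$x_t=z_t'\pi+v_t,\qquad y_t=\beta x_t+e_t,$$
with independent standard normal errors and $s=\|\pi\|^2$ small. If the first stage at date $t$ is estimated from the dates in a set $I_t$ not containing $t$, a natural statistic for $\beta=0$ is
$$\sum_t\sum_{j\in I_t}y_t\,z_t'z_j\,x_j .$$
Each pair $(t,j)$ contributes about $\beta s$ to the mean and about $K$ to the variance. Information is therefore proportional to the number of pairs.

An even sample split uses about $T^2/4$ pairs. An expanding window, $I_t=\{j<t\}$, uses about $T^2/2$. The jackknife uses about $T^2$.

Under sequential exogeneity, the terms with $j<t$ have mean zero under the null. Those with $j>t$ need not, since $z_j$ may depend on $y_t$. One might hope to use them anyway, because the instruments are observed and feedback would seem to be detectable. We show that it is not always detectable.

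## 3. Model and testing strategies

We observe $(y_t,x_t,z_t')$ for $t=1,\dots,T$, where $z_t$ is $K\times1$, and consider the model
$$y_t=\beta x_t+e_t,\qquad x_t=z_t'\pi+v_t. \tag{1}$$
Let $\mathcal F_t$ be generated by the observations up to date $t$. Sequential exogeneity is the condition
$$E(e_t\mid\mathcal F_{t-1},z_t)=0. \tag{2}$$
It leaves the distribution of $z_t$ given $\mathcal F_{t-1}$ unrestricted.

We test $\beta=0$ against $\beta>0$. Another null value $\beta_0$ is handled by replacing $y_t$ with $y_t-\beta_0x_t$. A test is a $[0,1]$-valued function $\varphi_T$ of the data. We fix $\alpha\in(0,1)$, write $\Phi$ for the standard normal cdf, and set $k_\alpha=\Phi^{-1}(1-\alpha)$.

As usual in this literature, size is required over a class of null distributions and power is compared at a benchmark. We use two null classes. The upper bound on power is proved for a narrow class, and our test is shown to be valid on a broad one. The envelope is then the same for every class in between.

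## 4. Assumptions and asymptotics

Fix constants $s>0$, $\rho\in\mathbb R$ and $M>3$. Matrix norms are operator norms unless otherwise indicated.

**Assumption 1 (Many instruments).** $K/T\to c\in(0,\infty)$.

The case $K>T$ is allowed.

**Assumption 2 (Broad null, $\mathcal A_T$).** $\beta=0$, condition (2) holds, and $E(e_t^4\mid\mathcal F_{t-1},z_t)\le M$.

The class $\mathcal A_T$ places no restriction on $x_t$ or $z_t$. In particular, the first stage in (1) may be misspecified.

**Assumption 3 (Narrow null, $\mathcal N_T$).** Model (1) holds with $\beta=0$ and some $\pi\in\mathbb R^K$. Moreover:

(i) $z_t\mid\mathcal F_{t-1}\sim N(0,\Sigma_t)$, where $\Sigma_t-I_K$ has rank at most two and norm at most $T^{-1/3}$;

(ii) $(e_t,\,v_t-\rho e_t)$ is independent of $(\mathcal F_{t-1},z_t)$ and is centred Gaussian, with a nonrandom covariance matrix within $T^{-1/3}$ of $I_2$.

For large $T$ we have $\mathcal N_T\subset\mathcal A_T$. We denote by $\mathcal N_T^0$ the subclass of $\mathcal N_T$ without feedback, in which $\Sigma_t=I_K$.

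**Assumption 4 (Benchmark, $P_h$).** Let $h\ge0$, $\delta=h/\sqrt T$ and $r_t=x_t-\rho y_t$. Under $P_h$,
$$r_t=z_t'\gamma+\eta_t,\qquad y_t=\delta z_t'\gamma+\varepsilon_t, \tag{3}$$
where $\gamma\sim N(0,(s/K)I_K)$, $z_t\sim N(0,I_K)$ and $\eta_t,\varepsilon_t\sim N(0,1)$ are mutually independent.

Given $\gamma$, (3) is model (1) with $\beta=\delta/(1+\rho\delta)$ and $\pi=(1+\rho\delta)\gamma$. Thus $\sqrt T\beta\to h$, while the reduced form error covariance stays fixed. The parameter $\rho$ measures endogeneity.

Since $\|\gamma\|^2\to_p s$, the quantity $E_h\varphi_T$ is power averaged over all first-stage directions at signal-to-noise ratio $s$. Each first-stage coefficient is of order $T^{-1/2}$.

For $u\in[0,1]$, let $q(u)\in(0,s]$ be the unique solution of
$$\frac uc=(1+q)\Big(\frac1q-\frac1s\Big). \tag{4}$$
Lemma S.1 shows that $q(u)$ is the limiting squared error of the ridge estimator of $\gamma$ based on $uT$ observations. The *learning curve* and its area are
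$$\ell(u)=s-q(u),\qquad J=J(s,c)=\int_0^1\ell(u)\,du. \tag{5}$$

The right side of (4) is strictly decreasing and strictly convex in $q$. Hence $\ell$ is strictly increasing and strictly concave, with $\ell(0)=0$. It follows that
$$\tfrac12\,\ell(1)<J<\ell(1). \tag{6}$$
Equation (4) also gives $\ell(u)=(u/c)\,s\,q(u)/(1+q(u))$. So $\ell(u)/s^2\to u/c$ and $J/\ell(1)\to1/2$ as $s\to0$.

## 5. The efficiency bound

The following proposition is our main result.

**Proposition 1 (Power envelope).** *Under Assumption 1, suppose that*
$$\limsup_{T\to\infty}\ \sup_{Q\in\mathcal N_T}E_Q\varphi_T\le\alpha .$$
*Then, for every $h>0$,*
$$\limsup_{T\to\infty}E_h\varphi_T\le\Phi\big(h\sqrt J-k_\alpha\big).$$

The test may depend on $s$ and $\rho$. The bound therefore applies to an investigator who knows the strength of the instruments and the degree of endogeneity.

In the least favourable null distribution, the instruments have conditional precision matrix
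$$I_K-\delta\,(a_tw_t'+w_ta_t').$$
Here $w_t$ is the current error in estimating $\gamma$, and $a_t$ is a function of past errors and instruments. The vector $w_t$ cannot be predicted from past data, so the predictive distribution of $z_t$ is unchanged to first order.

The perturbation does, however, correlate $z_t'w_t$ with $z_t'a_t$, and this shifts the predictive mean of $x_t$. We choose $a_t$ so that the shift matches the one produced by the alternative. A small drift in the error covariance does the same for the current observation. Only the pairs with $j<t$ in Section 2 remain informative.

We say that a test has *information* $J'$ if $E_h\varphi_T\to\Phi(h\sqrt{J'}-k_\alpha)$ for every $h>0$. Exceeding the bound entails a complete loss of size control.

**Corollary 1 (Size failure).** *Under Assumption 1, if a test has information $J'>J$, then $\sup_{Q\in\mathcal N_T}E_Q\varphi_T\to1$.*

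## 6. Attaining the bound

Section 6.1 presents a test that attains the envelope. Section 6.2 compares it with what can be achieved without feedback.

### 6.1 A recursive test

Tuning parameters are estimated from the first $n=\lfloor T^{3/4}\rfloor$ observations. With all sums taken over these observations, set
$$\hat\sigma^2=\frac1n\sum y_t^2,\qquad \hat\rho=\frac{\sum x_ty_t}{\sum y_t^2},\qquad \hat\theta=\frac{\sum_{t\ne j}x_tx_jz_t'z_j}{n(n-1)},\qquad \hat\omega^2=\frac1n\sum(x_t-\hat\rho y_t)^2-\hat\theta ,$$
where $0/0=0$. The statistic $\hat\theta$ is a moment estimator of the kind studied by Dicker (2014). Replace $\hat\theta$ and $\hat\omega^2$ by $1/\log T$ if they fall below that value. Then put
$$\hat s=\hat\theta/\hat\omega^2,\qquad \hat B=\max\{\hat\sigma^2\hat\omega^2J(\hat s,K/T),\ 1/\log T\}.$$

For $t>n$, compute the expanding-window ridge estimator
$$\hat m_t=\Big(\frac K{\hat s}I_K+\sum_{j<t}z_jz_j'\Big)^{-1}\sum_{j<t}z_j(x_j-\hat\rho y_j).$$
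Let $d_t$ be $z_t'\hat m_t$ censored at $\pm T^{1/8}$, and let $\xi_t=d_ty_t/(T\hat B)^{1/2}$.

Let $\tau$ be the first date at which $\sum_{n<j\le t}\xi_j^2\ge1$, with $\tau=T$ if there is no such date. With $U\sim N(0,1)$ independent of the data, define
$$S_T=\sum_{n<t\le\tau}\xi_t+\Big(1-\sum_{n<t\le\tau}\xi_t^2\Big)_+^{1/2}U. \tag{7}$$
The test rejects when $S_T>k_\alpha$.

**Proposition 2 (Uniform size).** *For every $x\in\mathbb R$, $\sup_{Q\in\mathcal A_T}|Q(S_T\le x)-\Phi(x)|\to0$.*

**Proposition 3 (Efficiency).** *Under Assumption 1, for all $s>0$, $\rho\in\mathbb R$ and $h\ge0$, $S_T\to_dN(h\sqrt J,1)$ under $P_h$.*

Together, Propositions 1–3 show that $\Phi(h\sqrt J-k_\alpha)$ is the exact asymptotic power envelope under sequential exogeneity. We add three remarks.

(i) A single test attains the envelope for all $s$, $\rho$ and $h$.

(ii) Stopping and randomization fix the total variance of (7) at one under arbitrary feedback. At the benchmark both are asymptotically negligible.

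(iii) Proposition 2 requires no instrument strength. Inverting the test therefore gives identification-robust confidence sets.

### 6.2 Comparison with the case of no feedback

Stack the observations in $y$, $r$ and the $T\times K$ matrix $Z$. Let $Ar$ be the vector of leave-one-out ridge predictions of $r$, with penalty $K/s$. The matrix $A$ depends only on $Z$ and has a zero diagonal. Define the jackknife statistic
$$S_T^{\rm jk}=y'Ar/\|Ar\|.$$

**Proposition 4 (No feedback).** *Under Assumption 1, $S_T^{\rm jk}\to_dN(0,1)$ uniformly over $\mathcal N_T^0$. Under $P_h$, $S_T^{\rm jk}\to_dN(h\sqrt{\ell(1)},1)$.*

The classes $\mathcal N_T^0$ and $\mathcal N_T$ differ only by feedback. By (6), the possibility of feedback therefore strictly lowers attainable power, even at a benchmark where none is present. By Corollary 1, the jackknife test has asymptotic size one on $\mathcal N_T$.

## 7. Numerical illustration

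Write $q_1=q(1)$. Integrating (4) with respect to $q$ gives
$$J=s-q_1-c\Big[\log\frac s{q_1}+\Big(1-\frac1s\Big)(s-q_1)-\frac{s^2-q_1^2}{2s}\Big].$$

Table 1 evaluates this formula and compares it with two other procedures. A single split at fraction $u$, with a ridge first stage, has information $(1-u)\ell(u)$ by the argument of Lemma S.1. For $c<1$, the inverse of Bekker's (1994) asymptotic variance of the limited information maximum likelihood [LIML] estimator is $s^2/\{s+c/(1-c)\}$.

| $c$ | $s$ | Jackknife, $\ell(1)$ | LIML | Bound, $J$ | $J/\ell(1)$ | Best split $/\,\ell(1)$ |
|---|---|---|---|---|---|---|
| 0.5 | 0.1 | 0.0156 | 0.0091 | 0.0082 | 0.53 | 0.27 |
| 0.5 | 1 | 0.586 | 0.500 | 0.352 | 0.60 | 0.33 |
| 0.1 | 0.1 | 0.0488 | 0.0474 | 0.0295 | 0.60 | 0.33 |
| 0.1 | 1 | 0.901 | 0.900 | 0.719 | 0.80 | 0.54 |

*Table 1: Asymptotic information of alternative procedures.*

In these designs, robustness to feedback costs between 20% and 47% of the jackknife's information. A single split loses considerably more than is necessary. The LIML value exceeds $J$ in all four rows, so Corollary 1 applies to any test with LIML's local power in these designs.

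## 8. Conclusions

We have determined the efficiency bound for IV inference with proportionally many, sequentially exogenous instruments. Later data cannot be used to improve the instrument for earlier dates. An expanding-window ridge first stage is optimal, and its information is the area under the learning curve.

The envelope concerns average power at a Gaussian benchmark with fixed $s$ and $c$. We do not treat sparse first stages or sequences with $K/T\to0$. The least favourable feedback is very small at each date but has long memory. An investigator who is willing to assume that feedback dies out quickly faces a different null hypothesis, to which our bound need not apply.

---

# Supplement

## S.1 Notation and standard results

Write $P=P_0$ for the joint law of $\gamma$ and the data at $h=0$. Expectations and the symbols $o_p$, $O_p$ refer to $P$ unless otherwise stated. Define
$$C_t=\Big(\frac KsI_K+\sum_{j<t}z_jz_j'\Big)^{-1},\qquad m_t=C_t\sum_{j<t}z_jr_j,\qquad w_t=\gamma-m_t,$$
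$$q_t=z_t'C_tz_t,\qquad \iota_t=r_t-z_t'm_t,\qquad \kappa_t=q(t/T).$$
Note that $\|C_t\|\le s/K$ and $0<q(1)\le\kappa_t\le s$.

Under $P$, Gaussian conjugacy gives
$$w_t\mid\mathcal F_{t-1}\sim N(0,C_t),\qquad \iota_t\mid(\mathcal F_{t-1},z_t,y_t)\sim N(0,1+q_t),$$
and the updating equations
$$m_{t+1}=m_t+\frac{C_tz_t\iota_t}{1+q_t},\qquad C_{t+1}=C_t-\frac{C_tz_tz_t'C_t}{1+q_t}. \tag{S.1}$$

We use four standard results.

**(R1) Marčenko–Pastur law** (see Silverstein and Bai, 1995). If $t/K\to b\in[0,\infty)$, then $\operatorname{tr}C_t$ converges in probability to the positive solution $q$ of $1/q=1/s+b/(1+q)$.

**(R2) Gaussian quadratic forms** (Laurent and Massart, 2000, Lemma 1). If $X\sim N(0,D)$, then with probability at least $1-2e^{-x}$,
$$\big|\|X\|^2-\operatorname{tr}D\big|\le2(x\operatorname{tr}D^2)^{1/2}+2x\|D\| .$$

**(R3) Lenglart's inequality.** A martingale started at zero whose predictable variation is $O_p(b_T^2)$ is uniformly $O_p(b_T)$. The same holds with $o_p$ in both places. A sum of nonnegative adapted terms is $O_p(b_T)$ if the sum of their conditional means is.

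**(R4) Martingale central limit theorem** (McLeish, 1974, Theorem 2.3). If a martingale difference array satisfies $E\max_jX_j^2\to0$ and $\sum_jX_j^2\to_p1$, then $\sum_jX_j\to_dN(0,1)$.

## S.2 Auxiliary lemmas

The first lemma describes how the first stage is learned. Put
$$\Delta=T^{-1/2}\sum_{t=1}^Ty_tz_t'm_t .$$

**Lemma S.1.**

*(i) Uniformly in $t\le T$, the quantities $\operatorname{tr}C_t$, $q_t$ and $\|w_t\|^2$ equal $\kappa_t+o_p(1)$, and the quantities $\|m_t\|^2$ and $\gamma'm_t$ equal $s-\kappa_t+o_p(1)$.*

*(ii) For every $h>0$, $P_h$ is contiguous to $P$. For every $h\ge0$, $\Delta\to_dN(hJ,J)$ under $P_h$.*

The second lemma concerns the process that drives the least favourable feedback. Starting from $g_1=0$, define
$$a_t=\frac{C_tg_t}{\kappa_t},\qquad b_t=z_t(z_t'a_t)-a_t,\qquad g_{t+1}=g_t+(1+\kappa_t)y_tz_t-b_t. \tag{S.2}$$
Let $N_t=\sum_{j<t}z_jy_j$. The vectors $g_t$, $a_t$ and $N_t$ are $\mathcal F_{t-1}$-measurable. From now on, $g,N,C,m,w$ without a subscript denote the values at $t=T+1$.

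**Lemma S.2.**

*(i) $\max_t(\|g_t\|+\|N_t\|)=O_p(T)$ and $\max_t(\|a_t\|+\|C_tN_t\|)=O_p(1)$.*

*(ii) $\sum_t\{g_{t+1}'(m_{t+1}-m_t)-\kappa_ty_t\iota_t\}=o_p(T^{1/2})$.*

*(iii) $2N'Cg-g'Cg=\sum_t(\kappa_t-\kappa_t^2-\kappa_t\|a_t\|^2)+o_p(T)$.*

The third lemma allows us to integrate out $\gamma$.

**Lemma S.3.** *Let $p$ be $\mathcal F_T$-measurable with $\|p\|=O_p(T)$, and let $R=o_p(1)$. Then*
$$\log E\big[e^{\delta p'w+R}\mid\mathcal F_T\big]\ge\tfrac12\delta^2p'Cp-o_p(1).$$
*If $R$ is bounded above by a constant, the two sides differ by $o_p(1)$.*

## S.3 Proofs

### S.3.1 Proof of Lemma S.1

(i) By (R1), $\operatorname{tr}C_{\lceil uT\rceil}\to_pq(u)$ for each $u\in(0,1]$, and $\operatorname{tr}C_1=s=q(0)$. The convergence is uniform because $\operatorname{tr}C_t$ is monotone in $t$ and $q$ is continuous.

Next apply (R2) conditionally on $\mathcal F_{t-1}$, with $D=C_t$ and $x=2\log T$. Since $\operatorname{tr}C_t^2\le s^2/K$, a union bound gives the claims for $q_t$ and $\|w_t\|^2$.

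We have $\|\gamma\|^2\to_ps$, so $\max_t\|m_t\|=O_p(1)$. Given $\mathcal F_{t-1}$, $m_t'w_t$ is centred normal with variance at most $(s/K)\|m_t\|^2$. Hence $\max_t|m_t'w_t|=o_p(1)$. The remaining claims follow from
$$\|\gamma\|^2=\|m_t\|^2+2m_t'w_t+\|w_t\|^2,\qquad \gamma'm_t=\|m_t\|^2+m_t'w_t .$$

(ii) The joint log likelihood ratio is
$$\log\frac{dP_h}{dP}=\delta N'\gamma-\tfrac12\delta^2\|Z\gamma\|^2. \tag{S.3}$$
Since $\|Z\gamma\|^2/T\to_ps$, it converges in distribution under $P$ to $N(-h^2s/2,\,h^2s)$. Contiguity follows from Le Cam's first lemma.

The law of $(\gamma,Z,r)$ does not depend on $h$. Given these variables, $\Delta$ is normal under $P_h$, with
$$\text{mean }\ \frac hT\sum_t(z_t'\gamma)(z_t'm_t)\qquad\text{and variance }\ \frac1T\sum_t(z_t'm_t)^2 .$$
As $z_t$ is independent of $(\gamma,\mathcal F_{t-1})$, (R3) shows that the two sums differ from $\sum_t\gamma'm_t$ and $\sum_t\|m_t\|^2$ by $O_p(T^{1/2})$. By (i), the mean and variance converge to $hJ$ and $J$. ∎

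### S.3.2 Proof of Lemma S.2

(i) Under $P$, $g_t$ is a martingale, and
$$E(\|g_{t+1}-g_t\|^2\mid\mathcal F_{t-1})=(1+\kappa_t)^2K+(K+1)\|a_t\|^2 .$$
Moreover, $\|a_t\|\le s\|g_t\|/(Kq(1))$. So, for a constant $c_0$,
$$E\|g_{t+1}\|^2\le(1+c_0/K)E\|g_t\|^2+c_0K .$$
As $T/K$ is bounded, $E\|g\|^2=O(T^2)$. Similarly, $N_t$ is a martingale with $E\|N\|^2=TK$. Doob's inequality and $\|C_t\|\le s/K$ give (i).

For the remaining parts, set
$$\zeta_t=z_t'a_t,\qquad \nu_t=z_t'C_tN_t,\qquad \psi_t=(1+\kappa_t)y_t-\zeta_t,\qquad \epsilon_t=z_t'C_ta_t .$$
Then
$$g_{t+1}=g_t+a_t+\psi_tz_t,\qquad z_t'C_t(g_t+a_t)=\kappa_t\zeta_t+\epsilon_t. \tag{S.4}$$
By (i) and (R3),
$$\sum_t(y_t^2+\zeta_t^2+\nu_t^2)=O_p(T),\qquad \sum_t\epsilon_t^2=O_p(T^{-1}). \tag{S.5}$$

(ii) By (S.1) and (S.4), the $t$-th summand equals
$$\iota_t\Big\{\frac{\kappa_t\zeta_t+\epsilon_t+\psi_tq_t}{1+q_t}-\kappa_ty_t\Big\}
=\iota_t\,\frac{(\kappa_t-q_t)(\zeta_t-y_t)+\epsilon_t}{1+q_t}.$$
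These are martingale differences for the filtration in which $(z_t,y_t)$ is revealed before $r_t$. Their predictable variation is at most
$$2\sum_t\{(\kappa_t-q_t)^2(\zeta_t-y_t)^2+\epsilon_t^2\}.$$
This is $o_p(T)$ by Lemma S.1(i) and (S.5). Now apply (R3).

(iii) For vectors $X,Y$ and scalars $x,x^*$, (S.1) gives
$$(X+xz_t)'C_{t+1}(Y+x^*z_t)=X'C_tY+\frac{x\,z_t'C_tY+x^*z_t'C_tX+xx^*q_t-(z_t'C_tX)(z_t'C_tY)}{1+q_t}.$$
Apply this identity to $N_{t+1}=N_t+y_tz_t$ and to $g_{t+1}$ as written in (S.4).

In the resulting increments, replace $q_t$ by $\kappa_t$, and drop $\epsilon_t$ and $a_t'C_ta_t$. By Lemma S.1(i), (S.5) and the Cauchy–Schwarz inequality, the errors sum to $o_p(T)$. Up to these errors, the increments of $N_t'C_tg_t$ and $g_t'C_tg_t$ are, respectively,
$$N_t'C_ta_t+\frac{\kappa_ty_t\zeta_t+\psi_t\nu_t+\kappa_ty_t\psi_t-\kappa_t\nu_t\zeta_t}{1+\kappa_t},$$
$$2\kappa_t\|a_t\|^2+\frac{2\kappa_t\psi_t\zeta_t+\kappa_t\psi_t^2-\kappa_t^2\zeta_t^2}{1+\kappa_t}.$$

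Given $\mathcal F_{t-1}$, the vector $(y_t,\zeta_t,\nu_t)$ is centred Gaussian and $y_t$ is independent of the other two components. Its relevant conditional moments are
$$E y_t^2=1,\qquad E\zeta_t^2=\|a_t\|^2,\qquad E\zeta_t\nu_t=N_t'C_ta_t .$$
The conditional means of the two increments are therefore
$$\kappa_t\qquad\text{and}\qquad\kappa_t(1+\kappa_t)+\kappa_t\|a_t\|^2 .$$
By (i), their conditional variances are $O_p(1)$ uniformly in $t$. By (R3), the deviations from the conditional means sum to $O_p(T^{1/2})$. Summing over $t$, with $N_1=g_1=0$, proves (iii). ∎

### S.3.3 Proof of Lemma S.3

Given $\mathcal F_T$ we have $w\sim N(0,C)$. Hence
$$D=\exp(\delta p'w-\tfrac12\delta^2p'Cp)$$
is a conditional probability density, and $E(D^2\mid\mathcal F_T)=\exp(\delta^2p'Cp)=O_p(1)$.

For each $\epsilon>0$, the Cauchy–Schwarz inequality gives
$$E(D\,1\{|R|>\epsilon\}\mid\mathcal F_T)\le\{E(D^2\mid\mathcal F_T)\,P(|R|>\epsilon\mid\mathcal F_T)\}^{1/2}=o_p(1).$$
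Therefore $E(De^R\mid\mathcal F_T)\ge e^{-\epsilon}(1-o_p(1))$. If $R$ is bounded above, we also have $E(De^R\mid\mathcal F_T)\le e^{\epsilon}+o_p(1)$. As $\epsilon$ is arbitrary, both claims follow. ∎

### S.3.4 Proof of Proposition 1

Fix $h>0$ and take $T$ large.

*Step 1: the least favourable null.* Let $H_t=a_tw_t'+w_ta_t'$ if $\|a_t\|\|w_t\|\le\log T$, and $H_t=0$ otherwise. For fixed $\gamma$, the matrix $H_t$ is a function of past observations.

Define $Q_\gamma$ recursively as follows. Draw
$$z_t\sim N\big(0,(I_K-\delta H_t)^{-1}\big).$$
Independently, draw $(y_t,\eta_t)$ from the centred normal law with precision matrix
$$\begin{pmatrix}1&-\delta\kappa_t\\-\delta\kappa_t&1\end{pmatrix}.$$
Finally, set $r_t=z_t'\gamma+\eta_t$ and $x_t=r_t+\rho y_t$.

This is model (1) with $\beta=0$, $\pi=\gamma$, $e_t=y_t$ and $v_t-\rho e_t=\eta_t$. The matrix $\delta H_t$ has rank at most two and norm at most $2h\,T^{-1/2}\log T$. Hence $Q_\gamma\in\mathcal N_T$ for every $\gamma$.

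Let $Q$ be the joint law obtained by first drawing $\gamma\sim N(0,(s/K)I_K)$. Then $\limsup_TE_Q\varphi_T\le\alpha$.

*Step 2: the joint likelihood ratio.* With $\eta_t=r_t-z_t'\gamma$,
$$\log\frac{dQ}{dP}=\sum_t\Big\{\frac\delta2z_t'H_tz_t+\frac12\log\det(I_K-\delta H_t)+\delta\kappa_ty_t\eta_t+\frac12\log(1-\delta^2\kappa_t^2)\Big\}.$$
By Lemmas S.1(i) and S.2(i), $\max_t\|a_t\|\|w_t\|=O_p(1)$. With probability tending to one under $P$, the truncation in $H_t$ is therefore never active. On that event,
$$\tfrac12\log\det(I_K-\delta H_t)=-\delta a_t'w_t-\tfrac12\delta^2\{\|a_t\|^2\|w_t\|^2+(a_t'w_t)^2\}+O_p(T^{-3/2})$$
uniformly in $t$.

We have $\|w_t\|^2=\kappa_t+o_p(1)$ uniformly. Also $\sum_t(a_t'w_t)^2=O_p(1)$, by (R3) and $E\{(a_t'w_t)^2\mid\mathcal F_{t-1}\}\le(s/K)\|a_t\|^2$. Hence
$$\log\frac{dQ}{dP}=\delta G-\frac{\delta^2}2V+o_p(1), \tag{S.6}$$
where
$$G=\sum_t(b_t'w_t+\kappa_ty_t\eta_t),\qquad V=\sum_t(\kappa_t^2+\kappa_t\|a_t\|^2).$$
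The quantity $V$ depends on the data only.

*Step 3: the likelihood ratios of the data.* Given the data, $G$ is affine in $\gamma$. By (S.2), its slope is
$$\sum_t(b_t-\kappa_ty_tz_t)=N-g .$$
Thus $G=\hat G+(N-g)'w$, where $\hat G$ is the value of $G$ at $\gamma=m$.

Let $L_Q=E(dQ/dP\mid\mathcal F_T)$ and $L_h=E(dP_h/dP\mid\mathcal F_T)$. These are the likelihood ratios of the observed data. Lemma S.3 applied to (S.6) gives
$$\log L_Q\ge\delta\hat G+\frac{\delta^2}2\{(N-g)'C(N-g)-V\}-o_p(1). \tag{S.7}$$

Next apply Lemma S.3 to (S.3), with $R=\frac12(h^2s-\delta^2\|Z\gamma\|^2)$. This remainder is $o_p(1)$ and bounded above, so
$$\log L_h=\delta N'm+\frac{\delta^2}2N'CN-\frac{h^2s}2+o_p(1). \tag{S.8}$$

*Step 4: comparison.* Using $\eta_t=\iota_t-z_t'w_t$ and (S.2),
$$N'\gamma-G-T^{1/2}\Delta=\sum_t\{(g_{t+1}-g_t)'(\gamma-m_t)-\kappa_ty_t\iota_t\}.$$
Set $\gamma=m$ and sum by parts, recalling that $g_1=0$. The right side becomes the sum in Lemma S.2(ii). Therefore
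$$\delta(N'm-\hat G)=h\Delta+o_p(1).$$

For the quadratic terms, Lemma S.2(iii) gives
$$N'CN-(N-g)'C(N-g)+V=2N'Cg-g'Cg+V=\sum_t\kappa_t+o_p(T).$$
Since $T^{-1}\sum_t\kappa_t\to s-J$, subtracting (S.7) from (S.8) yields
$$\log\frac{L_h}{L_Q}\le h\Delta-\frac{h^2J}2+o_p(1). \tag{S.9}$$
By contiguity, (S.9) also holds under $P_h$.

*Step 5: the power bound.* Let $\lambda=\exp(h\sqrt J\,k_\alpha-h^2J/2)$. Since $0\le\varphi_T\le1$,
$$E_h\varphi_T-\lambda E_Q\varphi_T\le E(L_h-\lambda L_Q)_+=E_h\big(1-\lambda L_Q/L_h\big)_+ .$$
Let $X\sim N(hJ,J)$. By (S.9) and Lemma S.1(ii), the limit superior of the right side is at most
$$E\big(1-\lambda e^{-hX+h^2J/2}\big)_+ .$$
The integrand is positive exactly when $X>\sqrt J\,k_\alpha$. The factor $e^{-hX+h^2J/2}$ changes the law of $X$ to $N(0,J)$. The expectation therefore equals $\Phi(h\sqrt J-k_\alpha)-\lambda\alpha$.

Combining this with $\limsup_TE_Q\varphi_T\le\alpha$ proves the proposition. ∎

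### S.3.5 Proof of Corollary 1

Suppose that, along a subsequence, the size on $\mathcal N_T$ is at most some $\alpha'\in(0,1)$. The proof of Proposition 1 applies along that subsequence with level $\alpha'$. It gives
$$h\sqrt{J'}-k_\alpha\le h\sqrt J-k_{\alpha'}\qquad\text{for every }h>0 .$$
This is impossible when $J'>J$. ∎

### S.3.6 Proof of Proposition 2

Take any sequence of laws in $\mathcal A_T$. The variables $d_t$ and $\hat B$, and the event $\{t\le\tau\}$, are determined by $(\mathcal F_{t-1},z_t)$ for $t>n$. By (2), the terms $\xi_t1\{t\le\tau\}$ are martingale differences. Moreover,
$$E\max_t\xi_t^2\le T^{-3/4}(\log T)\,E\max_te_t^2\le T^{-3/4}(\log T)(TM)^{1/2}\to0 .$$

Write $U=T^{-1/2}\sum_{j=1}^TU_j$, with i.i.d. standard normal $U_j$ independent of the data. Let $\varrho=(1-\sum_{n<t\le\tau}\xi_t^2)_+^{1/2}\le1$, and append the increments $\varrho\,U_j/\sqrt T$ to the array.

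The extended array is a martingale difference array with sum $S_T$. Its largest square tends to zero in mean. Its sum of squares differs from one by at most
$$\max_t\xi_t^2+\Big|T^{-1}\sum_jU_j^2-1\Big|,$$
which tends to zero in probability. By (R4), $S_T\to_dN(0,1)$. As the sequence of laws was arbitrary, the convergence is uniform. ∎

### S.3.7 Proof of Proposition 3

By Lemma S.1(ii), it suffices to show that $S_T=\Delta/\sqrt J+o_p(1)$ under $P$.

Given $\gamma$, the U-statistic $\hat\theta$ has mean $\|\gamma\|^2$. Its variance is $O(n^{-1}+Kn^{-2})=o(1)$, uniformly over bounded $\gamma$. Together with the law of large numbers, this gives
$$(\hat\sigma^2,\hat\rho,\hat\omega^2,\hat s)\to_p(1,\rho,1,s).$$
By continuity of $J(\cdot,\cdot)$, $\hat B\to_pJ$.

Since $x_j-\hat\rho y_j=r_j+(\rho-\hat\rho)y_j$, the resolvent identity gives
$$\|\hat m_t-m_t\|\le|\hat s/s-1|\,\|m_t\|+\tfrac12|\hat\rho-\rho|\,(\hat s/K)^{1/2}\|y\|=o_p(1)$$
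uniformly in $t>n$.

Given $\mathcal F_{t-1}$, $z_t'\hat m_t\sim N(0,\|\hat m_t\|^2)$. Hence $\max_t|z_t'\hat m_t|=O_p(\sqrt{\log T})$, and with probability tending to one no $d_t$ is censored. By (R3), Lemma S.1(i) and $n/T\to0$,
$$\sum_{n<t\le T}\xi_t=\frac{\Delta}{\sqrt J}+o_p(1),\qquad \sum_{n<t\le uT}\xi_t^2\to_p\frac1J\int_0^u\ell(v)\,dv\quad(0<u\le1).$$

The last limit is below one for $u<1$ and equals one for $u=1$. So $\tau/T\to_p1$, and the coefficient of $U$ in (7) is $o_p(1)$.

Finally, the martingale $\sum_{\tau<t\le T}\xi_t$ has predictable variation at most
$$(T-\tau)\max_t\|\hat m_t\|^2/(T\hat B)=o_p(1).$$
It is therefore $o_p(1)$, and the claim follows. ∎

### S.3.8 Proof of Proposition 4

*Size.* Under $\mathcal N_T^0$ we can write $r=\tilde r+\Theta y$ with $\tilde r=Z\pi+\tilde\eta$. Here $\Theta$ is nonrandom and diagonal with $\|\Theta\|=O(T^{-1/3})$, and $Z$, $y$ and $\tilde\eta$ are independent. The vectors $y$ and $\tilde\eta$ have independent centred normal entries with variances $1+O(T^{-1/3})$.

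Given $(Z,\tilde r)$, the ratio $y'A\tilde r/\|A\tilde r\|$ is centred normal with variance $1+O(T^{-1/3})$. Since $A$ has a zero diagonal,
$$E\{(y'A\Theta y)^2+\|A\Theta y\|^2\mid Z\}=O(T^{-2/3})\|A\|_F^2,$$
where $\|\cdot\|_F$ is the Frobenius norm.

It remains to show that $\|A\|_F/\|A\tilde r\|$ is bounded in probability, uniformly in $\pi$. Let $\mu_A=E(\|A\tilde\eta\|^2\mid Z)$, which equals $(1+o(1))\|A\|_F^2$. The Laplace transform satisfies $E(e^{-x\|A\tilde\eta\|^2}\mid Z)\le(1+2x\mu_A)^{-1/2}$. Anderson's inequality, followed by Markov's inequality with $x=1/(2\epsilon\mu_A)$, gives
$$\Pr(\|A\tilde r\|^2\le\epsilon\mu_A\mid Z)\le\Pr(\|A\tilde\eta\|^2\le\epsilon\mu_A\mid Z)\le(e\epsilon)^{1/2}.$$
This proves the first claim.

*Power.* Put
$$\Gamma=I_T+(s/K)ZZ',\qquad W=ZCZ'=I_T-\Gamma^{-1},\qquad f=Wr,\qquad \mu=Z\gamma .$$
The leave-one-out formula is $(Ar)_t=(f_t-W_{tt}r_t)/(1-W_{tt})$.

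Also $W_{tt}/(1-W_{tt})=z_t'C^{(t)}z_t$, where $C^{(t)}$ is $C$ computed without observation $t$. We have $|\operatorname{tr}C^{(t)}-\operatorname{tr}C|\le s/K$. So (R1) and (R2) give $W_{tt}=\bar p+o_p(1)$ uniformly in $t$, where $\bar p=q_1/(1+q_1)$.

Given $Z$, the pair $(\mu,r)$ is centred Gaussian, with
$$\operatorname{Var}(r)=\Gamma,\qquad \operatorname{Var}(\mu)=\operatorname{Cov}(\mu,r)=\Gamma-I_T .$$
Moreover, $\|\Gamma\|=O_p(1)$ and $T^{-1}\operatorname{tr}\Gamma\to_p1+s$. The quadratic forms below therefore have conditional variances $O_p(T)$. Computing their conditional means gives
$$\frac{r'r}T\to_p1+s,\qquad \frac{f'r}T,\ \frac{\mu'r}T\to_ps,\qquad \frac{f'f}T,\ \frac{\mu'f}T\to_ps-\bar p .$$

Since $Ar=(f-\bar pr)/(1-\bar p)$ up to a vector of norm $o_p(T^{1/2})$, both $\|Ar\|^2/T$ and $\mu'Ar/T$ converge to
$$s-\frac{\bar p}{1-\bar p}=\ell(1).$$
Under $P_h$ and given $(\gamma,Z,r)$, the statistic $S_T^{\rm jk}$ is normal with variance one and mean $\delta\mu'Ar/\|Ar\|$. This mean converges in probability to $h\sqrt{\ell(1)}$. ∎
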